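\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\BE}{\mathrm{BE}}
\newcommand{\CBE}{\mathrm{CBE}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\un}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
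\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A Bakry--Émery theorem and cutoff]{A Bakry--Émery theorem and a cutoff criterion for quantum Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a noncommutative Bakry--Émery theorem. For quantum Markov semigroups over matrix algebras with detailed balance, the condition $\BE(K,\infty)$ with $K>0$ implies exponential decay of the relative entropy and, in the ergodic case, the logarithmic Sobolev inequality and hypercontractivity. Its complete version implies the complete modified logarithmic Sobolev inequality. The rate is $K$ divided by a logarithm of the number and size of the jump operators. Without any symmetry assumption, we also show that non-negative curvature and a product condition force cutoff in trace distance. The logarithmic factors in the logarithmic Sobolev inequality and in the cutoff criterion are of optimal order.
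\end{abstract}

\maketitle

\section{Introduction}

The $\Gamma_2$-criterion was introduced by Bakry and Émery \cite{BE85} in order to prove hypercontractivity: a diffusion semigroup with curvature at least $K>0$ satisfies the logarithmic Sobolev inequality with rate proportional to $K$. The criterion only involves the generator and the product, so it can be stated for any quantum Markov semigroup. In that setting it has led to $L_p$-Poincaré and transportation inequalities \cite{JZ15}, and Wirth and Zhang \cite{WZ23} derived a spectral gap estimate and a Bonnet--Myers theorem from its dimensional version $\BE(K,N)$.

The theorem of Bakry and Émery itself has been missing from this theory, since its proof rests on the chain rule. As remarked in \cite[Section 4.1]{WZ23}, even the modified logarithmic Sobolev inequality seemed out of reach of $\BE(K,\infty)$. It has been obtained instead from entropic curvature or from intertwining relations \cite{CM17,MWZ24}. To our knowledge, none of these curvature bounds was known to improve on the general estimates for hypercontractivity. Such estimates start from the spectral gap, and they lose the logarithm of the dimension or of an index, both for hypercontractivity \cite{TPK14} and for entropy decay \cite{GJLL25,GG26}. For an ergodic system of $m$ qubits this is a factor of at least $m$.

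For Markov chains, the lack of a chain rule has recently been overcome. Salez and Youssef \cite{SY25} proved the Bakry--Émery theorem for reversible chains, up to the logarithm of the smallest transition probability. Salez \cite{Sal24,Sal25} discovered that non-negative curvature also explains the cutoff phenomenon, and his criterion was sharpened in joint work with Pedrotti \cite{PS25,PS26}. For open quantum systems, the study of cutoff was initiated in \cite{KRW12}. It has been carried out for tensor powers and for solvable models (see also \cite{Ver20}), but we know of no general criterion.

\smallskip

In this article we establish both consequences of curvature for quantum Markov semigroups. The estimates involve a parameter $\Lambda$, defined in \eqref{eq:Lambda}. For trace-preserving semigroups it is comparable to the number of jump operators times the total rate. Under detailed balance and $\BE(K,\infty)$ with $K>0$, we show in Theorem \ref{thm:LSI} that the logarithmic Sobolev inequality (for ergodic semigroups) and its modified version hold with constant
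\begin{equation*}
\frac CK\log\Big(2+\frac\Lambda K\Big),
\end{equation*}
where $C$ is universal. The complete condition $\CBE(K,\infty)$ gives the complete modified inequality with the same constant. For $m$ qubits and $\Lambda/K$ polynomial in $m$, the loss is thus of order $\log m$. Under $\BE(0,\infty)$, with no symmetry assumption and with an arbitrary Hamiltonian part, we show in Theorem \ref{thm:window} and Corollary \ref{cor:cutoff} that cutoff occurs as soon as
\begin{equation*}
\tmix\gg\trel\log(2+\Lambda\trel).
\end{equation*}
For positive curvature the mixing window is of order at most $1/K$, whatever $\Lambda$ is.

From the commutative theory we borrow the duality argument of \cite{SY25} and the differential inequality between entropy and varentropy of \cite{Sal25,PS25}. Two of their ingredients have to be replaced. The first is a pointwise bound for the increments of $\log(\rho/\sigma)$ along the edges of a graph. Our substitute is an approximate chain rule for noncommuting $\rho$ and $\sigma$ (Theorem \ref{thm:chain}), in which long jumps are controlled by counting dimensions. The second is the fact that every observable has variance zero in a Dirac measure, which fails for pure states. We use instead that an initial state with maximal output relative entropy is an eigenstate of the one observable that matters.

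\smallskip

The article is organized as follows. Section \ref{sec:prelim} fixes the notation and recalls an integral formula for the relative entropy. The approximate chain rule is proved in Section \ref{sec:chain}. It is applied to logarithmic Sobolev inequalities in Section \ref{sec:LSI} and to cutoff in Section \ref{sec:cutoff}. Section \ref{sec:examples} contains examples, including those that show the optimality of the logarithms. In Section \ref{sec:open} we discuss the limits of the method.

\section{Quantum Markov semigroups and relative entropy}\label{sec:prelim}

Throughout, $\M=M_n(\IC)$ with $n\geq2$, and $\tr$ is the unnormalized trace. We write $\langle x,y\rangle=\tr(x^*y)$, $\norm{\cdot}_p$ for the Schatten norms and $\norm{\cdot}$ for the operator norm. Adjoints of maps on $\M$ are denoted by $\dagger$. States are identified with density matrices, $\rho(x)=\tr(\rho x)$, and $\Var_\rho(x)=\rho(x^2)-\rho(x)^2$ for $x=x^*$. The letter $C$ stands for universal constants that may change from line to line.

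\subsection{Lindblad generators}
Let $P_t=e^{-t\L}$ be a quantum Markov semigroup on $\M$ with $\L\neq0$, written in Lindblad form:
\begin{equation}\label{eq:Lindblad}
\L x=k^*x+xk-2\sum_{j=1}^dv_j^*xv_j,\qquad k=V+iH,\quad V=\sum_{j=1}^dv_j^*v_j,\quad H=H^*.
\end{equation}
We put $\lambda=\norm k$. Then $\norm V,\norm H\leq\lambda$, and the eigenvalues of $\L$ have modulus at most $4\lambda$. For a state $\rho$ we write $\rho_t=P_t^\dagger\rho$. We always assume that there is a faithful invariant state $\sigma$, and we set
\begin{equation}\label{eq:Lambda}
\Lambda=d\lambda+\sum_{j=1}^d\left(\norm{\sigma^{1/2}v_j\sigma^{-1/2}}^2+\norm{\sigma^{-1/2}v_j\sigma^{1/2}}^2\right).
\end{equation}
If $\sigma=\un/n$, then $d\lambda\leq\Lambda\leq3d\lambda$. The semigroup is called \emph{ergodic} if $P_tx\to\sigma(x)\un$ for all $x$.

\subsection{The Bakry--Émery condition}
The carré du champ is
\begin{equation*}
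\Gamma(x)=\frac12\big(x^*\L x+(\L x)^*x-\L(x^*x)\big)=\sum_j\abs{[v_j,x]}^2.
\end{equation*}
Following \cite{WZ23}, we say that $(P_t)$ satisfies $\BE(K,\infty)$ if $\Gamma(P_tx)\leq e^{-2Kt}P_t\Gamma(x)$ for all $x\in\M$ and $t\geq0$. This is equivalent to $\Gamma_2\geq K\Gamma$, where $\Gamma_2$ is the iterated carré du champ. The condition $\CBE(K,\infty)$ means that $(P_t\otimes\id_{M_m(\IC)})$ satisfies $\BE(K,\infty)$ for every $m$.

Since $P_t\abs x^2-\abs{P_tx}^2=2\int_0^tP_s\Gamma(P_{t-s}x)\,ds$, the condition $\BE(K,\infty)$ implies
\begin{equation}\label{eq:local}
\frac{e^{2Kt}-1}K\,\Gamma(P_tx)\leq P_t\abs x^2-\abs{P_tx}^2\leq\frac{1-e^{-2Kt}}K\,P_t\Gamma(x).
\end{equation}
For $K=0$ both fractions are to be read as $2t$.

\subsection{Relative entropy}
For positive definite $\rho,\sigma$ of equal trace let
\begin{equation*}
u=\log\rho-\log\sigma,\qquad D(\rho\|\sigma)=\tr(\rho u).
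\end{equation*}
The relative entropy $D$ is extended to singular arguments as usual. If $\sigma$ is invariant, the entropy production is
\begin{equation*}
\I(\rho)=-\frac d{dt}\Big|_{t=0}D(\rho_t\|\sigma)=\rho(\L u).
\end{equation*}

For $s>0$ let $Z_s$ be the unique solution of $\sigma Z_s+sZ_s\rho=\rho-\sigma$, and put
\begin{equation}\label{eq:Q}
Q_s(\rho,\sigma)=\langle Z_s,\rho-\sigma\rangle=\norm{\sigma^{1/2}Z_s}_2^2+s\norm{Z_s\rho^{1/2}}_2^2.
\end{equation}
By the Cauchy--Schwarz inequality, every $Y\in\M$ satisfies
\begin{equation}\label{eq:CS}
\abs{\langle Y,\rho-\sigma\rangle}^2\leq Q_s(\rho,\sigma)\left(\norm{\sigma^{1/2}Y}_2^2+s\norm{Y\rho^{1/2}}_2^2\right).
\end{equation}
We fix orthonormal eigenbases $\sigma\abs{a\rangle\hspace{-0.28em}}\!=\sigma_a|a\rangle$ and $\rho|b\rangle=\rho_b|b\rangle$. The letters $a,a'$ will index eigenvectors of $\sigma$, and $b,b'$ those of $\rho$. The representation of $D$ in the next lemma is from \cite{LR99}.

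\begin{lemma}\label{lem:integral}
We have
\begin{equation*}
u=\int_0^\infty Z_s\,\frac{ds}{1+s},\qquad D(\rho\|\sigma)=\int_0^\infty Q_s(\rho,\sigma)\,\frac{ds}{(1+s)^2}.
\end{equation*}
If $\sigma$ is invariant, then
\begin{equation*}
\I(\rho)=2\int_0^\infty\big(\sigma(\Gamma(Z_s^*))+s\rho(\Gamma(Z_s))\big)\,\frac{ds}{(1+s)^2}.
\end{equation*}
\end{lemma}

\begin{proof}
The matrix elements of $Z_s$ are given by
\begin{equation}\label{eq:Z}
\frac{\langle a|Z_s|b\rangle}{1+s}=\langle a|b\rangle\left(\frac1{s+\sigma_a/\rho_b}-\frac1{s+1}\right),
\end{equation}
and the first two formulas follow by integration. Next, $Q_s$ is the maximum over $Y$ of $2\Re\langle Y,\rho-\sigma\rangle-\sigma(YY^*)-s\rho(Y^*Y)$, and it is attained at $Z=Z_s$. Evolving both $\rho$ and $\sigma$ by $P_t^\dagger$, we find
\begin{align*}
\frac d{dt}\Big|_{t=0}Q_s&=-2\Re\langle\L Z,\rho-\sigma\rangle+\sigma(\L(ZZ^*))+s\rho(\L(Z^*Z))\\
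&=2\Re\langle\L Z,\sigma Z+sZ\rho-(\rho-\sigma)\rangle-2\sigma(\Gamma(Z^*))-2s\rho(\Gamma(Z)).
\end{align*}
The first term in the last line vanishes, which gives the third formula.
\end{proof}

\section{An approximate chain rule}\label{sec:chain}

For classical diffusions the chain rule gives $\rho(\Gamma(u))=\I(\rho)$. In this section we prove that the left side is bounded by a logarithmic multiple of the right side, up to a small error. All that is needed is that $\rho$ does not grow too fast on subspaces of small mass. We then show that non-negative curvature guarantees this along the semigroup. No symmetry is assumed.

\begin{theorem}\label{thm:chain}
Let $\rho$ be a faithful state and $\beta\geq0$. Suppose that
\begin{equation}\label{eq:regular}
-\tr(p\,\L^\dagger\rho)\leq\beta\rho(p)^{1/2}\quad\text{for every projection }p\in\M.
\end{equation}
Then for every $\delta\in(0,1]$,
\begin{equation*}
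\rho\big(\Gamma(\log\rho-\log\sigma)\big)\leq4\log(1/\delta)\,\I(\rho)+C\delta\big(\Lambda+\sqrt d\,\beta\big).
\end{equation*}
\end{theorem}

We first show that jumps which lower the eigenvalue of $\rho$ by a large factor are rare. For $i,r\in\mathbb Z$ let $e_i$ be the spectral projection of $\rho$ for the interval $[2^i,2^{i+1})$, and set
\begin{equation*}
F_r=\sum_j\sum_i\norm{e_{i-r}v_j\rho^{1/2}e_i}_2^2.
\end{equation*}

\begin{lemma}\label{lem:flux}
Under \eqref{eq:regular} we have $F_r\leq(\lambda+\beta/2)(2^{1-r}d)^{1/2}$ for all $r\in\mathbb Z$.
\end{lemma}

\begin{proof}
Let $p_i$ be the projection onto the span of the ranges of $e_{i-r}v_je_i$, $1\leq j\leq d$. Then $p_i\leq e_{i-r}$ and $\tr p_i\leq d\tr e_i$. Hence $p=\sum_ip_i$ is a projection with
\begin{equation*}
\rho(p)\leq\sum_i2^{i-r+1}d\tr e_i\leq2^{1-r}d.
\end{equation*}
We have $e_{i-r}v_je_i=p_iv_je_i$ and $2\sum_jv_j\rho v_j^*=k\rho+\rho k^*-\L^\dagger\rho$. Therefore
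\begin{equation*}
F_r\leq\sum_j\norm{pv_j\rho^{1/2}}_2^2=\Re\tr(pk\rho)-\frac12\tr(p\,\L^\dagger\rho)\leq\Big(\lambda+\frac\beta2\Big)\rho(p)^{1/2},
\end{equation*}
where we used $\abs{\tr(pk\rho)}\leq\norm{p\rho^{1/2}}_2\norm{k\rho^{1/2}}_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Put $y_j(s)=[v_j,Z_s]\rho^{1/2}/(1+s)$. By Lemma \ref{lem:integral},
\begin{equation*}
[v_j,u]\rho^{1/2}=\int_0^\infty y_j(s)\,ds,\qquad\sum_j\int_0^\infty s\norm{y_j(s)}_2^2\,ds\leq\frac12\I(\rho).
\end{equation*}
We split the first integral in a way that depends on the matrix element. Write $[v_j,u]\rho^{1/2}=M_j+T_j$, where
\begin{equation*}
\langle a|M_j|b\rangle=\int_{\delta^2x}^{x/\delta^2}\langle a|y_j(s)|b\rangle\,ds,\qquad x=\frac{\sigma_a}{\rho_b}.
\end{equation*}
The integral of $1/s$ over this interval is $4\log(1/\delta)$. So the Cauchy--Schwarz inequality gives $\sum_j\norm{M_j}_2^2\leq2\log(1/\delta)\I(\rho)$, and
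\begin{equation}\label{eq:split}
\rho(\Gamma(u))=\sum_j\norm{M_j+T_j}_2^2\leq4\log(1/\delta)\,\I(\rho)+2\sum_j\norm{T_j}_2^2.
\end{equation}

The remainder $T_j$ can be computed exactly. By \eqref{eq:Z},
\begin{equation*}
\langle a|y_j(s)|b\rangle=\rho_b^{1/2}\left(\sum_{a'}\frac{\langle a|v_j|a'\rangle\langle a'|b\rangle}{s+\sigma_{a'}/\rho_b}-\sum_{b'}\frac{\langle a|b'\rangle\langle b'|v_j|b\rangle}{s+\sigma_a/\rho_{b'}}\right).
\end{equation*}
In both sums the numerators add up to $\langle a|v_j|b\rangle$. We may therefore replace each factor $1/(s+x')$ by $1/(s+x')-1/(s+x)$. For $x'>0$ we have
\begin{equation*}
\left(\int_0^{\delta^2x}+\int_{x/\delta^2}^\infty\right)\left(\frac1{s+x'}-\frac1{s+x}\right)ds=\phi(x/x'),
\end{equation*}
where $\phi(z)=\log(1+\delta^2z)-\log(1+\delta^2/z)$. The ratio $x/x'$ equals $\sigma_a/\sigma_{a'}$ in the first sum and $\rho_{b'}/\rho_b$ in the second. With the modular operators $\Delta_\sigma y=\sigma y\sigma^{-1}$ and $\Delta_\rho y=\rho y\rho^{-1}$, this means that
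\begin{equation}\label{eq:T}
T_j=\big(\phi(\Delta_\sigma)v_j\big)\rho^{1/2}-\big(\phi(\Delta_\rho)v_j\big)\rho^{1/2}.
\end{equation}

For the first term we use the Mellin inversion formula
\begin{equation*}
\log(1+z)=\int_\IR\frac{z^{1/2+it}}{(1+2it)\cosh\pi t}\,dt,\qquad z>0.
\end{equation*}
The maps $\Delta_\sigma^{it}$ preserve the operator norm, and $\int_\IR dt/\cosh\pi t=1$. Thus $\norm{\phi(\Delta_\sigma)v_j}\leq\delta(\norm{\Delta_\sigma^{1/2}v_j}+\norm{\Delta_\sigma^{-1/2}v_j})$, and
\begin{equation*}
\sum_j\norm{(\phi(\Delta_\sigma)v_j)\rho^{1/2}}_2^2\leq2\delta^2\Lambda.
\end{equation*}

For the second term we use $\phi(z)^2\leq\delta^2z+\log^2(1+\delta^2/z)$, which follows from $\log^2(1+z)\leq z$. Grouping the eigenvalues of $\rho$ dyadically, we get
\begin{align*}
\sum_j\norm{(\phi(\Delta_\rho)v_j)\rho^{1/2}}_2^2&=\sum_{j,b,b'}\abs{\langle b'|v_j|b\rangle}^2\rho_b\,\phi(\rho_{b'}/\rho_b)^2\\
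&\leq\delta^2\sum_j\rho(v_jv_j^*)+\sum_{r\in\mathbb Z}F_r\log^2(1+\delta^22^{r+1}).
\end{align*}
The first sum in the last line is at most $d\lambda$. Since $z^{-1/2}\log^2(1+z)\leq C\min\{z^{3/2},z^{-1/4}\}$, we have $\sum_r2^{-r/2}\log^2(1+\delta^22^{r+1})\leq C\delta$. By Lemma \ref{lem:flux}, the second sum is then at most $C\delta\sqrt d(\lambda+\beta)$. Inserting these bounds into \eqref{eq:T} and \eqref{eq:split} completes the proof.
\end{proof}

\begin{corollary}\label{cor:chain}
Suppose that $(P_t)$ satisfies $\BE(0,\infty)$. Let $\rho$ be a state and $t>0$ be such that $\rho_t$ is faithful, and put $u_t=\log\rho_t-\log\sigma$. Then for every $\delta\in(0,1]$,
\begin{equation*}
\rho_t(\Gamma(u_t))\leq4\log(1/\delta)\,\I(\rho_t)+C\delta\Lambda\big(1+(\lambda t)^{-1/2}\big).
\end{equation*}
\end{corollary}

\begin{proof}
For self-adjoint $y$ we have
\begin{equation}\label{eq:Ly}
\L y=\sum_j\big(v_j^*[v_j,y]+[v_j,y]^*v_j\big)-i[H,y].
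\end{equation}
Hence $\abs{\rho(\L y)}\leq2\sqrt\lambda\,\rho(\Gamma(y))^{1/2}+2\lambda\,\rho(y^2)^{1/2}$. Take $y=P_tp$ for a projection $p$. Then $y^2\leq P_tp$, and $\Gamma(y)\leq P_tp/(2t)$ by \eqref{eq:local}. As $\rho(\L y)=\tr(p\,\L^\dagger\rho_t)$, the state $\rho_t$ satisfies \eqref{eq:regular} with $\beta=2\lambda+\sqrt{2\lambda/t}$. Now apply Theorem \ref{thm:chain}.
\end{proof}

\section{Logarithmic Sobolev inequalities}\label{sec:LSI}

In this section we prove the noncommutative Bakry--Émery theorem. We first obtain a logarithmic Sobolev inequality with a defect, and then remove the defect with the help of the spectral gap.

\subsection{Detailed balance and the main result}
Assume that $(P_t)$ satisfies the \emph{$\sigma$-detailed balance condition} ($\sigma$-DBC), that is, $\sigma(P_t(x)y)=\sigma(xP_t(y))$ for all $x,y\in\M$. By Alicki's theorem (see \cite[Theorem 3.1]{CM17}), the form \eqref{eq:Lindblad} can be chosen such that
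\begin{equation}\label{eq:Alicki}
H=0,\qquad\sigma v_j\sigma^{-1}=e^{-\theta_j}v_j,\qquad v_{j^*}=e^{\theta_j/2}v_j^*,\qquad\theta_{j^*}=-\theta_j
\end{equation}
for real numbers $\theta_j$ and an involution $j\mapsto j^*$. We fix such a form. Then $\Lambda=d\lambda+2\sum_j\norm{v_j}^2\cosh\theta_j$.

The kernel $\N$ of $\L$ is the commutant of the $v_j$, and $E=\lim_{t\to\infty}P_t$ is a conditional expectation onto $\N$. From \eqref{eq:Alicki} we get $\L^\dagger(\sigma^{1/2}y\sigma^{1/2})=\sigma^{1/2}(\L y)\sigma^{1/2}$. So every invariant state has the form $\sigma^{1/2}y\sigma^{1/2}$ with $y\in\N$. Consequently, \eqref{eq:Alicki} holds for \emph{every} faithful invariant state, with the same $v_j$, $\theta_j$ and $\Lambda$. When a faithful state $\rho$ is given, we can and will take $\sigma=E^\dagger\rho$.

The Dirichlet form is
\begin{equation*}
\E(\xi)=\sum_j\norm{v_j\xi-e^{\theta_j/2}\xi v_j}_2^2=\langle\xi,\hat\L\xi\rangle,\qquad\hat\L\xi=V\xi+\xi V-2\Phi(\xi),
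\end{equation*}
where $\Phi(\xi)=\sum_je^{\theta_j/2}v_j^*\xi v_j=\sum_je^{\theta_j/2}v_j\xi v_j^*$. One has $\hat\L(\sigma^{1/4}x\sigma^{1/4})=\sigma^{1/4}(\L x)\sigma^{1/4}$, so $\hat\L$ and $\L$ have the same spectrum.

\begin{theorem}\label{thm:LSI}
Suppose that $(P_t)$ satisfies the $\sigma$-DBC and $\BE(K,\infty)$ with $K>0$. There is a universal constant $C$ such that the following hold with
\begin{equation*}
T=\frac CK\log\Big(2+\frac\Lambda K\Big).
\end{equation*}
\begin{enumerate}[(a)]
\item If $(P_t)$ is ergodic, then $D(\rho\|\sigma)\leq T\,\E(\sqrt\rho)$ for all states $\rho$. Moreover, the norms $\norm x_{p,\sigma}=\norm{\sigma^{1/(2p)}x\sigma^{1/(2p)}}_p$ satisfy
\begin{equation*}
\norm{P_tx}_{q,\sigma}\leq\norm x_{p,\sigma}\qquad\text{for }1<p\leq q<\infty\text{ and }t\geq\frac T4\log\frac{q-1}{p-1}.
\end{equation*}
\item Whether or not $(P_t)$ is ergodic, $D(\rho\|E^\dagger\rho)\leq T\,\I(\rho)$ for all faithful states $\rho$. Hence, for all states $\rho$ and $t\geq0$,
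\begin{equation*}
D(\rho_t\|E^\dagger\rho)\leq e^{-t/T}D(\rho\|E^\dagger\rho).
\end{equation*}
\item If $(P_t)$ satisfies $\CBE(K,\infty)$, then (b) holds for $(P_t\otimes\id_{M_m(\IC)})$ with the same $T$ for every $m$.
\end{enumerate}
\end{theorem}

The hypotheses of the theorem are in force for the rest of this section. Letting $t\to\infty$ in \eqref{eq:local}, we obtain the Poincaré inequality
\begin{equation}\label{eq:Poincare}
K\sigma(\abs{x-Ex}^2)\leq\sigma(\Gamma(x)),\qquad x\in\M.
\end{equation}
So the non-zero eigenvalues of $\L$ and $\hat\L$ are at least $K$. In particular, $K\leq4\lambda$.

\subsection{The defective inequality}
Parts (b) and (c) of the next lemma are well known.

\begin{lemma}\label{lem:Dirichlet}
For a faithful state $\rho$ and self-adjoint $x,\eta\in\M$ we have
\begin{enumerate}[(a)]
\item $\abs{\rho(\L x)}\leq2\,\E(\sqrt\rho)^{1/2}\rho(\Gamma(x))^{1/2}$,
\item $4\,\E(\sqrt\rho)\leq\I(\rho)$,
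\item $\E(\abs\eta)\leq\E(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi=\sqrt\rho$. By \eqref{eq:Ly}, $\rho(\L x)=2\Re\sum_j\langle v_j\xi,[v_j,x]\xi\rangle$. The number
\begin{equation*}
\sum_je^{\theta_j/2}\langle\xi v_j,[v_j,x]\xi\rangle=\tr\big([\xi,\Phi(\xi)]x\big)
\end{equation*}
is purely imaginary. Thus
\begin{equation}\label{eq:duality}
\rho(\L x)=2\Re\sum_j\langle v_j\xi-e^{\theta_j/2}\xi v_j,[v_j,x]\xi\rangle,
\end{equation}
and (a) follows.

For (b), take $x=u$ and note that $[v_j,\log\sigma]=\theta_jv_j$. Put $\alpha=\abs{\langle b'|v_j|b\rangle}^2\rho_b$ and $\alpha'=e^{\theta_j}\abs{\langle b'|v_j|b\rangle}^2\rho_{b'}$. Then \eqref{eq:duality} reads $\I(\rho)=2\sum\sqrt\alpha(\sqrt\alpha-\sqrt{\alpha'})\log(\alpha/\alpha')$, with the sum over the triples $(j,b,b')$ such that $\alpha\neq0$. The substitution $(j,b,b')\mapsto(j^*,b',b)$ exchanges $\alpha$ and $\alpha'$, so
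\begin{equation*}
\I(\rho)=\sum(\alpha-\alpha')\log(\alpha/\alpha')\geq4\sum(\sqrt\alpha-\sqrt{\alpha'})^2=4\,\E(\xi).
\end{equation*}
Finally, $\E(\eta)-\E(\abs\eta)=8\tr(\eta_+\Phi(\eta_-))\geq0$.
\end{proof}

The following argument combines the scheme of \cite{SY25} with Corollary \ref{cor:chain}.

\begin{proposition}\label{prop:defective}
Let $T_0=CK^{-1}\log(2+\Lambda/K)$ with a sufficiently large universal $C\geq2$. Then every positive definite $A\in\M$ satisfies
\begin{equation*}
D(A\|E^\dagger A)\leq T_0\,\E(\sqrt A)+\tr A.
\end{equation*}
\end{proposition}

\begin{proof}
By homogeneity we may assume that $A=\rho$ is a state, and we take $\sigma=E^\dagger\rho$. Every $\rho_t$ dominates a multiple of $\sigma$ and is therefore faithful. Abbreviate $\E=\E(\sqrt\rho)$, and let $r(t)=C\delta\Lambda(1+(\lambda t)^{-1/2})$ be the error term from Corollary \ref{cor:chain}. By Lemma \ref{lem:Dirichlet}(a), the condition $\BE(K,\infty)$ and that corollary,
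\begin{align*}
\I(\rho_t)^2=\rho(\L P_tu_t)^2&\leq4\E\,\rho(\Gamma(P_tu_t))\\
&\leq4e^{-2Kt}\E\,\rho_t(\Gamma(u_t))\leq4e^{-2Kt}\E\,\big(4\log(1/\delta)\I(\rho_t)+r(t)\big).
\end{align*}
Solving this quadratic inequality and using $2\sqrt{\E r}\leq\E+r$, we get
\begin{equation*}
\I(\rho_t)\leq16\log(1/\delta)e^{-2Kt}\E+e^{-Kt}(\E+r(t)).
\end{equation*}
Since $\rho_t\to\sigma$ and $K\leq4\lambda$, integration over $t\in(0,\infty)$ yields
\begin{equation*}
D(\rho\|\sigma)\leq\frac{8\log(1/\delta)+1}K\,\E+C_1\delta\frac\Lambda K
\end{equation*}
with a universal constant $C_1$. It remains to choose $\delta=(2+C_1\Lambda/K)^{-1}$.
\end{proof}

\subsection{Removing the defect}
For ergodic semigroups we use the noncommutative Rothaus lemma of Olkiewicz and Zegarlinski \cite[Section 4]{OZ99}; see also \cite[Theorem 2.3]{BRS26}. It says that for a state $\rho$ and $\eta=\sqrt\rho-\langle\sqrt\sigma,\sqrt\rho\rangle\sqrt\sigma$,
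\begin{equation}\label{eq:Rothaus}
D(\rho\|\sigma)\leq D\big(\eta^2\,\big\|\,\tr(\eta^2)\sigma\big)+2\norm\eta_2^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:LSI}(a)]
Here $E^\dagger A=\tr(A)\sigma$, so Proposition \ref{prop:defective} extends to $A=\eta^2$ by continuity. We have $\E(\abs\eta)\leq\E(\eta)=\E(\sqrt\rho)$ and $K\norm\eta_2^2\leq\E(\eta)$. Hence \eqref{eq:Rothaus} gives $D(\rho\|\sigma)\leq(T_0+3/K)\E(\sqrt\rho)$. For ergodic semigroups with the $\sigma$-DBC, the logarithmic Sobolev inequality with constant $T$ implies the stated norm estimates \cite{OZ99,BDR20}.
\end{proof}

Without ergodicity the defect in Proposition \ref{prop:defective} cannot be removed in general \cite{BR22}. It can, however, be traded for entropy production. Gao and Wang \cite{GW26} carried this out under a hyperboundedness assumption, also by means of a square-root remainder. We give a direct argument adapted to our situation.

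\begin{lemma}\label{lem:tight}
Let $\rho$ be a faithful state with $\rho\geq\sigma/2$, where $\sigma=E^\dagger\rho$. Then $D(\rho\|\sigma)\leq CT_0\,\I(\rho)$.
\end{lemma}

\begin{proof}
Write $\xi=\sqrt\rho=\xi_0+\eta$, where $\xi_0$ is the orthogonal projection of $\xi$ onto
\begin{equation*}
\ker\hat\L=\{\zeta\in\M:v_j\zeta=e^{\theta_j/2}\zeta v_j\text{ for all }j\}.
\end{equation*}
This space is stable under adjoints and under multiplication by $\N$. Thus $\xi_0$ and $\eta$ are self-adjoint and $E^\dagger(\xi_0\eta+\eta\xi_0)=0$. Moreover, $v_j\xi_0^2=e^{\theta_j}\xi_0^2v_j$ and $\sum_je^{\theta_j}v_jv_j^*=V$ give $\L^\dagger(\xi_0^2)=0$. It follows that
\begin{equation*}
\sigma=\xi_0^2+E^\dagger(\eta^2),\qquad\xi_0^2\leq\sigma\leq2\rho,\qquad\eta^2\leq2\rho+2\xi_0^2\leq6\rho.
\end{equation*}
For $\epsilon\in(0,1]$ put $A=\eta^2+\epsilon\sigma$, so that $A\leq8\rho$ and $E^\dagger A\leq2\sigma$.

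Fix $s>0$. Let $Z=Z_s$, $Y=Z-EZ$, $Q=Q_s(\rho,\sigma)$ and $Q'=Q_s(A,E^\dagger A)$. By \eqref{eq:Poincare} and $\sigma\leq2\rho$,
\begin{equation}\label{eq:G}
G^2:=\norm{\sigma^{1/2}Y}_2^2+s\norm{Y\sigma^{1/2}}_2^2\leq\frac2K\big(\sigma(\Gamma(Z^*))+s\rho(\Gamma(Z))\big).
\end{equation}
We have $\langle Y,\sigma\rangle=0$ and
\begin{equation*}
Q=\langle Z,\rho-E^\dagger\rho\rangle=\langle Y,\rho\rangle=\langle Y,\xi\xi_0\rangle+\langle Y,\xi_0\eta\rangle+\langle Y,\eta^2\rangle.
\end{equation*}
The second term has modulus at most $G\norm\eta_2$. The third equals $\langle Z,A-E^\dagger A\rangle$. By \eqref{eq:CS} for the pair $(A,E^\dagger A)$ and by \eqref{eq:Q}, its modulus is at most $\sqrt{8QQ'}$.

For the first term let $c=\xi^{-1}\xi_0=\un-\xi^{-1}\eta$. Both $c$ and $\sigma^{1/2}\xi^{-1}$ have operator norm at most $\sqrt2$. Multiplying the equation $\rho=\sigma+\sigma Z+sZ\rho$ by $c$ from the right, we get
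\begin{equation*}
\xi\xi_0=\sigma-\sigma\xi^{-1}\eta+\sigma Zc+sZ\xi\xi_0.
\end{equation*}
Together with \eqref{eq:Q}, this shows
\begin{align*}
\abs{\langle Y,\xi\xi_0\rangle}&\leq\sqrt2\,\norm{\sigma^{1/2}Y}_2\big(\norm\eta_2+\norm{\sigma^{1/2}Z}_2\big)+s\norm{Y\xi_0}_2\norm{Z\xi}_2\\
&\leq\sqrt2\,G\norm\eta_2+(\sqrt2+1)G\sqrt Q.
\end{align*}
Altogether $Q\leq3G\norm\eta_2+3G\sqrt Q+\sqrt{8QQ'}$, and so $Q\leq C(G^2+\norm\eta_2^2+Q')$.

We integrate this against the probability measure $(1+s)^{-2}ds$. By \eqref{eq:G} and Lemma \ref{lem:integral},
\begin{equation*}
D(\rho\|\sigma)\leq C\big(K^{-1}\I(\rho)+\norm\eta_2^2+D(A\|E^\dagger A)\big).
\end{equation*}
Apply Proposition \ref{prop:defective} to the last term and let $\epsilon\to0$. The claim follows, because both $\E(\abs\eta)$ and $K\norm\eta_2^2$ are at most $\E(\eta)=\E(\xi)\leq\I(\rho)/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LSI}(b) and (c)]
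Let $\rho$ be faithful, $\sigma=E^\dagger\rho$ and $\bar\rho=(\rho+\sigma)/2$. In the identity
\begin{equation*}
D(\rho\|\sigma)=2D(\bar\rho\|\sigma)+D(\rho\|\bar\rho)+D(\sigma\|\bar\rho),
\end{equation*}
the last two terms do not increase under the semigroup, by data processing. Hence $2\I(\bar\rho)\leq\I(\rho)$.

Next, let $\psi(t)=D((1-t)\sigma+t\rho\|\sigma)$, so that $\psi(0)=\psi'(0)=0$. We have $\psi''(t)=\gamma((1-t)\sigma+t\rho)$, where
\begin{equation*}
\gamma(\omega)=\int_0^\infty\tr\big((\rho-\sigma)(\omega+r)^{-1}(\rho-\sigma)(\omega+r)^{-1}\big)\,dr.
\end{equation*}
The function $\gamma$ is decreasing in $\omega$ and homogeneous of degree $-1$. So $(1-t)\psi''(t)$ is non-increasing, and
\begin{equation*}
\psi(1)=\int_0^1(1-t)\psi''\,dt\leq4\int_0^{1/4}(1-t)\psi''\,dt\leq12\int_0^{1/4}\big(\tfrac12-t\big)\psi''\,dt\leq12\psi\big(\tfrac12\big).
\end{equation*}
Thus $D(\rho\|\sigma)\leq12D(\bar\rho\|\sigma)$, and Lemma \ref{lem:tight} for $\bar\rho$ gives the first claim of (b). The exponential decay follows from Grönwall's lemma, and for singular $\rho$ by approximation.

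For (c), note that $P_t\otimes\id$ satisfies \eqref{eq:Alicki} with the jump operators $v_j\otimes\un$ and the state $\sigma\otimes\un/m$. It therefore has the same parameter $\Lambda$.
\end{proof}

\section{The cutoff phenomenon}\label{sec:cutoff}

In this section we no longer assume detailed balance. We suppose only that the \emph{relaxation time} $\trel$, the least constant such that
\begin{equation*}
\Var_\sigma(x)\leq\trel\,\sigma(\Gamma(x))\qquad\text{for all }x=x^*,
\end{equation*}
is finite. Since $\frac d{dt}\Var_\sigma(P_tx)=-2\sigma(\Gamma(P_tx))$, we then have
\begin{equation}\label{eq:decay}
\Var_\sigma(P_tx)\leq e^{-2t/\trel}\Var_\sigma(x).
\end{equation}
In particular, $(P_t)$ is ergodic. The non-zero eigenvalues of $\L$ have real part at least $1/\trel$, so $\trel\geq1/(4\lambda)$. Under the $\sigma$-DBC, $\trel$ is the inverse of the spectral gap.

\subsection{The mixing window}
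The worst-case distance to equilibrium and the mixing time are
\begin{equation*}
\dist(t)=\max_\rho\frac12\norm{\rho_t-\sigma}_1=\max_\rho\max_{0\leq y\leq\un}(\rho_t-\sigma)(y),\qquad\tmix(\epsilon)=\min\{t\geq0:\dist(t)\leq\epsilon\}.
\end{equation*}
A sequence of semigroups exhibits \emph{cutoff} if $\tmix(1-\epsilon)/\tmix(\epsilon)\to1$ for every $\epsilon\in(0,1/2)$. We set
\begin{equation*}
t_*=\trel\log(2+\Lambda\trel).
\end{equation*}

\begin{theorem}\label{thm:window}
Let $\epsilon\in(0,1/2)$.
\begin{enumerate}[(a)]
\item If $(P_t)$ satisfies $\BE(0,\infty)$, then
\begin{equation*}
\tmix(\epsilon)-\tmix(1-\epsilon)\leq\frac C{\epsilon^3}\left(\sqrt{\tmix(1-\epsilon)\,t_*}+t_*\right).
\end{equation*}
\item If $(P_t)$ satisfies $\BE(K,\infty)$ with $K>0$, then
\begin{equation*}
\tmix(\epsilon)-\tmix(1-\epsilon)\leq\frac1{2K}\log\Big(1+\frac2{\epsilon^3}\Big).
\end{equation*}
\end{enumerate}
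\end{theorem}

Part (b) is the quantum counterpart of \cite[Corollary 1]{PS26}. The following criterion is an immediate consequence of the theorem.

\begin{corollary}\label{cor:cutoff}
A sequence of quantum Markov semigroups satisfying $\BE(0,\infty)$ exhibits cutoff if $\tmix(\epsilon)/t_*\to\infty$ for some $\epsilon\in(0,1)$. If they satisfy $\BE(K,\infty)$ with $K>0$, where $K$ may vary along the sequence, the condition $K\tmix(\epsilon)\to\infty$ is also sufficient.
\end{corollary}

\begin{remark}
Under the $\sigma$-DBC, testing with an eigenvector of $\L$ gives $\dist(t)\geq e^{-t/\trel}/2$. Cutoff then requires $\tmix/\trel\to\infty$, so our criterion is necessary up to the logarithm.
\end{remark}

\subsection{Varentropy of extremal states}
If a state $\rho$ is supported in an eigenspace of $P_tx$, where $x=x^*$, then
\begin{equation}\label{eq:eigenstate}
\Var_{\rho_t}(x)=\rho\big(P_t(x^2)-(P_tx)^2\big),
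\end{equation}
and \eqref{eq:local} controls this variance. We will apply this to the maximizers in
\begin{equation*}
h(t)=\max_\rho D(\rho_t\|\sigma).
\end{equation*}

\begin{lemma}\label{lem:extremal}
For every state $\rho$ and $t>0$, the state $\rho_t$ is faithful. The function $h$ is non-increasing and locally Lipschitz on $(0,\infty)$. If $\BE(0,\infty)$ holds, then for almost every $t>0$ and every maximizer $\rho$ for $h(t)$,
\begin{equation*}
h'(t)=-\I(\rho_t),\qquad\Var_{\rho_t}(u_t)\leq2t\,\rho_t(\Gamma(u_t)).
\end{equation*}
\end{lemma}

\begin{proof}
Put $v_j(s)=e^{sk}v_je^{-sk}$. By the Dyson expansion, the range of $e^{tk}\rho_te^{tk^*}$ is spanned by the vectors $v_{j_l}(s_l)\cdots v_{j_1}(s_1)\zeta$, where $l\geq0$, $0<s_1<\dots<s_l<t$ and $\zeta$ is in the range of $\rho$. By analyticity in $(s_1,\dots,s_l)$, this span does not depend on $t>0$. So the rank of $\rho_t$ is constant for $t>0$, and it is full because $\rho_t\to\sigma$.

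Thus $D(\rho_t\|\sigma)$ is a smooth function of $(t,\rho)$ for $t>0$, and $h$ is locally Lipschitz by compactness. It is non-increasing by data processing. For a maximizer $\rho$, the function $s\mapsto D(\rho_s\|\sigma)$ touches $h$ from below at $t$. This gives the formula for $h'(t)$ wherever the derivative exists.

The derivative of $\rho\mapsto D(\rho_t\|\sigma)$ in the direction of another state $\rho'$ is $(\rho'-\rho)(P_tu_t)$. At a maximizer it is non-positive for all $\rho'$. Hence $\rho$ is supported in the top eigenspace of $P_tu_t$. The variance bound now follows from \eqref{eq:eigenstate} and \eqref{eq:local}.
\end{proof}

We also need a quantum version of the reverse Pinsker inequality of \cite{Sal24}. We derive it with the Nussbaum--Szkoła distribution \cite{NS09}.

\begin{lemma}\label{lem:Pinsker}
If $\rho$ is a faithful state with $\frac12\norm{\rho-\sigma}_1\leq1-\epsilon$, then
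\begin{equation*}
D(\rho\|\sigma)\leq\frac2\epsilon\left(1+\Var_\rho(u)^{1/2}\right).
\end{equation*}
\end{lemma}

\begin{proof}
Under the probability measure $\mathbb P(a,b)=\rho_b\abs{\langle a|b\rangle}^2$, the random variable $W=\log(\rho_b/\sigma_a)$ has mean $D(\rho\|\sigma)$ and variance $\Var_\rho(u)$. Moreover, $\mathbb Ee^{-W}=1$. The Powers--Størmer inequality $\norm{\sqrt\rho-\sqrt\sigma}_2^2\leq\norm{\rho-\sigma}_1$ gives $\mathbb Ee^{-W/2}=\tr(\sqrt\rho\sqrt\sigma)\geq\epsilon$. With $w=2\log(2/\epsilon)\leq2/\epsilon$, the Cauchy--Schwarz inequality yields
\begin{equation*}
\epsilon\leq\mathbb Ee^{-W/2}\leq\frac\epsilon2+\mathbb P(W<w)^{1/2}.
\end{equation*}
So $\mathbb P(W<w)\geq\epsilon^2/4$, and Chebyshev's inequality gives $\mathbb EW\leq w+2\Var_\rho(u)^{1/2}/\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}]
(a) Put $\ell=\log(2+\Lambda\trel)$ and
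\begin{equation*}
t_1=\tmix(1-\epsilon)+4\trel,\qquad w=\sqrt{t_1t_*}+t_*,\qquad t_2=t_1+w.
\end{equation*}
For $t\geq t_1$ we have $\lambda t\geq1$ and $\dist(t)\leq1-\epsilon$. We combine Lemmas \ref{lem:Pinsker} and \ref{lem:extremal} with Corollary \ref{cor:chain} for $\delta=e^{-\ell}$, noting that $\delta\Lambda\leq1/\trel$. For almost every $t\in[t_1,t_2]$ this gives
\begin{equation*}
\epsilon^2h(t)^2\leq8+16t\left(4\ell\,\abs{h'(t)}+\frac C\trel\right)\leq C_1t_2\left(\ell\,\abs{h'(t)}+\frac1\trel\right)
\end{equation*}
with a universal constant $C_1$.

If $\epsilon^2h(t_2)^2>2C_1t_2/\trel$, then by monotonicity $\epsilon^2h^2\leq2C_1t_2\ell\abs{h'}$ almost everywhere on $[t_1,t_2]$. Integrating $(1/h)'$ then gives $h(t_2)\leq2C_1t_2\ell/(\epsilon^2w)$. We have $t_2t_*\leq2w^2$ and $\trel\leq2t_*$. So in either case
\begin{equation}\label{eq:h}
\trel\,h(t_2)\leq C\left(\frac{\sqrt{t_2\trel}}\epsilon+\frac{t_2t_*}{\epsilon^2w}\right)\leq\frac{Cw}{\epsilon^2}.
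\end{equation}

It remains to pass from entropy to trace distance. Let
\begin{equation*}
s=\trel\left(\frac{h(t_2)+1}\epsilon+\log\frac2\epsilon\right).
\end{equation*}
For $0\leq y\leq\un$, let $p$ be the spectral projection of $P_sy$ for the interval $(\sigma(y)+\epsilon/2,\infty)$. By \eqref{eq:decay} and Chebyshev's inequality, $\sigma(p)\leq\exp(-2(h(t_2)+1)/\epsilon)$. If $p\neq0$, data processing for the measurement $\{p,\un-p\}$ gives, for every state $\rho$,
\begin{equation*}
\rho_{t_2}(p)\log\frac1{\sigma(p)}\leq h(t_2)+\log2.
\end{equation*}
Thus $\rho_{t_2}(p)\leq\epsilon/2$. Since $P_sy\leq(\sigma(y)+\epsilon/2)\un+p$, we get $\rho_{t_2+s}(y)\leq\sigma(y)+\epsilon$. Therefore $\tmix(\epsilon)\leq t_2+s$, and the claim follows from \eqref{eq:h}.

(b) Let $t_0=\tmix(1-\epsilon)$, let $w$ be the asserted bound, and let $0\leq y\leq\un$. For $z=P_wy$ we have $P_w(y^2)-z^2\leq z-z^2\leq\un/4$. So \eqref{eq:local} gives
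\begin{equation*}
\frac{\norm{\Gamma(z)}}K\leq\frac1{4(e^{2Kw}-1)}=\frac{\epsilon^3}8.
\end{equation*}
Let $\sigma(y)+\gamma$ be the largest eigenvalue of $P_{t_0}z$, and let $\rho$ be a state supported in the corresponding eigenspace. We have to show that $\gamma\leq\epsilon$, and we may assume $\gamma>0$.

By \eqref{eq:eigenstate} and \eqref{eq:local}, $\Var_{\rho_{t_0}}(z)\leq\epsilon^3/8$. Letting $t\to\infty$ in \eqref{eq:local} gives the same bound for $\Var_\sigma(z)$. The means of $z$ in these two states differ by $\gamma$. For the spectral projection $p$ of $z$ for $(\sigma(y)+\gamma/2,\infty)$, Chebyshev's inequality therefore yields
\begin{equation*}
1-\epsilon\geq(\rho_{t_0}-\sigma)(p)\geq1-\frac{\epsilon^3}{\gamma^2}.
\end{equation*}
Hence $\gamma\leq\epsilon$.
\end{proof}

\section{Examples}\label{sec:examples}

Intertwining curvature bounds imply Bakry--Émery bounds \cite{MWZ24}. So Theorem \ref{thm:LSI} adds hypercontractivity to the entropy decay known for ergodic semigroups on matrix algebras with positive intertwining curvature. Below we discuss the optimality of our results and a class of semigroups for which the cutoff criterion is easy to check. In all of these examples $\sigma=\un/n$.

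\subsection{Depolarizing semigroup}
Let $\L x=x-\sigma(x)\un$. As jump operators we can take the $n^2$ Weyl unitaries divided by $\sqrt2\,n$, so that $\Lambda=n^2/2+1$. A direct computation gives
\begin{equation*}
\Gamma(x)=\frac12\abs{\L x}^2+\frac12\sigma(\abs{\L x}^2)\un,\qquad\Gamma_2(x)=\frac14\abs{\L x}^2+\frac34\sigma(\abs{\L x}^2)\un.
\end{equation*}
Thus $\BE(1/2,\infty)$ holds, and Theorem \ref{thm:LSI} gives $T\leq C\log n$. A pure state has $D(\rho\|\sigma)=\log n$ and $\E(\sqrt\rho)\leq1$. Hence the constant in Theorem \ref{thm:LSI}(a) is of optimal order.

The same formulas show that $\Gamma_2(x)\geq\frac14\Gamma(x)+\frac18\abs{\L x}^2$. This is the condition $\BE(1/4,8)$ of \cite{WZ23}, and it holds for every $n$. So the logarithmic Sobolev constant cannot be bounded in terms of the parameters $K$ and $N$ alone.

\subsection{Random unitary semigroups}\label{subsec:unitary}
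Let $U_1,\dots,U_d$ be unitaries with $d\geq2$, let $(p_j)$ be a probability vector, and put
\begin{equation*}
\L=-\sum_jp_j\partial_j,\qquad\partial_jx=U_j^*xU_j-x.
\end{equation*}
Suppose that $\L$ commutes with each $\partial_j$. This is the case for Pauli strings or Weyl operators with arbitrary weights. It is also the case if the $U_j$ represent the elements of a finite group and $p$ is a class function. Here $\Lambda=d/2+1$ and
\begin{equation*}
\Gamma(x)=\frac12\sum_jp_j\abs{\partial_jx}^2,\qquad\Gamma_2(x)=\frac12\sum_jp_j\Gamma(\partial_jx)=\frac14\sum_{i,j}p_ip_j\abs{\partial_i\partial_jx}^2.
\end{equation*}
These formulas persist under amplification, so $\CBE(0,\infty)$ holds. If every $U_j^2$ is a scalar, then $\L=\L^\dagger$ and $\partial_j^2=-2\partial_j$. The diagonal terms then give $\CBE(2\min_jp_j,\infty)$, and Theorem \ref{thm:LSI} applies when all $p_j$ are positive.

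Now assume that $\trel<\infty$ and start from a pure state. With probability at least $3/4$ there are at most $4t$ jumps up to time $t$. In that event the state lies in a fixed subspace of dimension at most $d^{4t+1}$. Hence $\dist(t)\geq3/4-d^{4t+1}/n$, and
\begin{equation*}
\tmix(1/2)\geq\frac14\left(\frac{\log(n/4)}{\log d}-1\right).
\end{equation*}
By Corollary \ref{cor:cutoff}, cutoff occurs whenever
\begin{equation*}
\frac{\log n}{\trel\,\log d\,\log(2+d\,\trel)}\to\infty.
\end{equation*}
For instance, every sequence of Pauli semigroups on $m\to\infty$ qubits with polynomially many jump operators, total rate $1$ and $\trel=o(m/\log^2m)$ exhibits cutoff. It is not necessary to locate the mixing time or the worst initial state.

\subsection{Optimality of the cutoff criterion}
Let $n=2^m$ and $d=12m$. Choose Pauli strings $U_1,\dots,U_d$ such that every Pauli string other than $\un$ anticommutes with at least $d/4$ of them. By Hoeffding's inequality, a uniformly random choice fails with probability at most $4^me^{-d/8}<1$. Let $\L_0$ be the generator from Subsection \ref{subsec:unitary} with $p_j=1/d$, and denote its distance to equilibrium by $\dist_0$.

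The non-zero eigenvalues of $\L_0$ lie in $[1/2,2]$, so $\dist_0(t)\leq2^{m/2}e^{-t/2}$. After at most $i$ jumps, a pure state lies in a fixed subspace of dimension at most $\sum_{l\leq i}\binom dl$. This shows that $\dist_0(cm)\to1$ for a small constant $c\in(0,1/2)$. Thus $\tmix$ is of order $m$, and Theorem \ref{thm:window} gives cutoff with a window of order at most $\sqrt{m\log m}$.

We now add a rare reset, as in the classical counterexamples to the product condition (see \cite{PS26}):
\begin{equation*}
\L x=\L_0x+\frac1m\big(x-\sigma(x)\un\big).
\end{equation*}
This is again a Pauli generator, so it satisfies $\CBE(0,\infty)$. Its relaxation time is of order $1$. It has $4^m$ jump operators, so $t_*$ is of order $m$. Since $\dist(t)=e^{-t/m}\dist_0(t)$, we have for large $m$
\begin{equation*}
\tmix(1/2)\geq cm,\qquad\tmix(1-\epsilon)\leq m\log\frac1{1-\epsilon}.
\end{equation*}
Taking $\epsilon$ small, we see that there is no cutoff, although $\tmix(1/2)/t_*$ stays bounded away from zero. Hence the logarithm in Corollary \ref{cor:cutoff} cannot be replaced by a function of smaller order.

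\section{The role of the jump rate and of detailed balance}\label{sec:open}

The logarithm in Theorem \ref{thm:LSI} contains the ratio $\lambda/K$ as well as the number $d$ of jump operators. This comes from the additive error in Theorem \ref{thm:chain}. The commutative theorem of \cite{SY25} has no such term, and it is not a special case of ours. We do not know whether $T\leq C\log(2d)/K$ holds for all tracially symmetric semigroups. We also make no claim about the optimality of the logarithm in parts (b) and (c) of Theorem \ref{thm:LSI}.

Detailed balance plays no role in Sections \ref{sec:chain} and \ref{sec:cutoff}. In the proof of the defective inequality it enters through Lemma \ref{lem:Dirichlet}(a), and it also ensures that $\Lambda$ does not depend on the invariant state. An estimate of the form of Lemma \ref{lem:Dirichlet}(a) for ergodic KMS-symmetric generators would extend Proposition \ref{prop:defective} to that class, which contains the Gibbs samplers for noncommuting Hamiltonians. We leave this question open.

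\end{document}
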